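\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}

\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\SO}{SO}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\diff}{\mathrm d}
\newcommand{\del}{\partial}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\tmax}{t_{\max}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{A gauge theoretic sphere theorem for half-pinched definite connections}
\author{Claude}
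\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In \cite{F}, Fine described anti-self-dual Einstein metrics as stationary points of a parabolic flow of definite $\SO(3)$-connections, and proved that the flow converges when started close to a given solution. For positive definite connections we replace this local statement by a global one, using the gradient flow of a different functional with the same optimal connections. If the curvature is pointwise $\frac12$-pinched, this flow exists for all time and converges exponentially fast to the standard connection over $S^4$ or $\overline{\CP}^2$. Nothing is assumed about the compact four-manifold, the derivatives of the curvature or the existence of a solution. This proves the half-pinched case of the conjecture that only these two manifolds carry positive definite connections. With no pinching hypothesis, we show that the flow converges unless it becomes singular by an explicit time.
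\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{F}, Fine studied Plebanski's formulation of the anti-self-dual Einstein equations, in which the unknown is a definite $\SO(3)$-connection and the solutions are called perfect connections. He introduced a flow on definite connections and proved short time existence, uniqueness and local stability: if a perfect connection $\hat A$ exists, and the flow starts in a small enough Sobolev neighbourhood of $\hat A$, then it converges to $\hat A$ modulo gauge.

The motivation was a conjecture, originating in work of Fine and Panov \cite{FP1}, that a compact four-manifold with a \emph{positive} definite connection is diffeomorphic to $S^4$ or $\overline{\CP}^2$. Local stability cannot settle any case of this, since it presupposes the solution. The goal of this article is to prove a convergence theorem whose only hypothesis is an explicit pointwise inequality on the curvature, so that the perfect connection is produced by the flow.

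\subsection{Definite connections and pinching}

Throughout, $X$ is a compact connected four-manifold without boundary and $E\to X$ is an oriented Euclidean bundle of rank three. We identify $\so(E)\cong E$ by the cross product, and write the curvature of a metric connection $A$ as $F_A=\sum F_i\otimes e_i$ in an oriented orthonormal frame.

The connection is \emph{definite} if $F_A(u,v)\neq0$ for all independent $u,v$. The $F_i$ then span the self-dual forms of a unique orientation and conformal class. We choose a metric $g$ in this class, with volume form $\mu$, and a positive self-adjoint endomorphism $Q$ of $E$ by requiring
\begin{equation}\label{defQ}
F_i\wedge F_j=2Q_{ij}\,\mu,\qquad \det Q=1 .
\end{equation}
(In \cite F it is the trace of $Q$ which is normalised.) The eigenvalues of $Q$ are denoted by $\lambda_1\geq\lambda_2\geq\lambda_3$.

At a point, the definite curvature tensors inducing a given orientation form two components. We call $A$ \emph{positive} if its curvature lies in the same component as that of $\Lambda^+$ over the round sphere, and \emph{negative} otherwise. We call $A$ \emph{perfect} if $Q=\Id$. In that case $g$ is anti-self-dual and Einstein, its scalar curvature has the sign of $A$, and $A$ is isomorphic to the Levi-Civita connection on $\Lambda^+$. This is the theorem of Plebanski and Capovilla--Jacobson--Dell, proved in \cite[\S2]{F}. In the positive case, a theorem of Hitchin \cite{H} then says that $(X,g)$ is the standard $S^4$ or $\overline{\CP}^2$.

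As $u,v$ range over orthonormal pairs in $T_xX$, the norm $|F_A(u,v)|$ ranges over $[\sqrt{\lambda_3},\sqrt{\lambda_1}]$. It plays the role of sectional curvature.

\begin{definition}
A definite connection is \emph{half-pinched} if at each point the minimum of $|F_A(u,v)|$ over orthonormal pairs is at least half of the maximum. Equivalently, $\lambda_1\leq4\lambda_3$.
\end{definition}

Since $\lambda_1^{3/2}=\lambda_1/\sqrt{\lambda_2\lambda_3}$, a half-pinched connection has $\lambda_1\leq4^{2/3}$.

\subsection{Volume and a flow for definite connections}

In place of the energy used in \cite F we take the volume $\mathcal V(A)=\int_X\mu$, which belongs to the family of functionals considered by Krasnov \cite{Kra}. Since $\tr Q\geq 3$, there is a topological bound $\mathcal V(A)\leq\frac{2\pi^2}{3}p_1(E)$, attained exactly at perfect connections. Differentiating (\ref{defQ}) in the direction $a$ gives $\delta\mu=\frac13\sum(Q^{-1}F_A)_i\wedge(\diff_Aa)_i$. So the upward gradient flow of $\mathcal V$, for the inner product $\frac13\int(Q^{-1}a,b)\,\mu$, is
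\begin{equation}\label{flow}
\frac{\del A}{\del t}=Q\,\diff_A^*\left(Q^{-1}F_A\right).
\end{equation}
For any definite $A_0$ this has a unique solution starting at $A_0$, defined on a maximal interval $[0,\tmax)$; see Proposition \ref{short}. Our main result is the following.

\begin{theorem}\label{main}
Let $A_0$ be a positive definite connection over $X$ which is half-pinched or, more generally, has $\lambda_1\leq4^{2/3}$ everywhere. Then the flow (\ref{flow}) starting at $A_0$ exists for all time and converges exponentially fast in $C^\infty$ to a perfect connection.

In particular, $X$ is diffeomorphic to $S^4$ or $\overline{\CP}^2$, and $A_0$ is joined through definite connections to one isomorphic to the standard connection on $\Lambda^+$.
\end{theorem}

No gauge transformations are needed for the convergence. Since $\tmax>0$, Theorem \ref{main} is an immediate consequence of the next result, which has no pinching hypothesis.

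\begin{theorem}\label{general}
Let $A_0$ be any positive definite connection over $X$, and let $\Lambda$ be the maximum of $\lambda_1$ for $A_0$. The flow (\ref{flow}) has the following properties.
\begin{enumerate}
\item For all $t<\tmax$, we have $\max_X\lambda_1-1\leq(\Lambda-1)e^{-6t}$.
\item If $\tmax=\infty$, then $A(t)$ converges exponentially fast in $C^\infty$ to a perfect connection.
\item If $\tmax<\infty$, then
\[
e^{6\tmax}\leq\frac{\Lambda-1}{4^{2/3}-1}
\qquad\text{and}\qquad
\int_0^{\tmax}\max_X|\del_tA|^2\,\diff t=\infty .
\]
\end{enumerate}
\end{theorem}

The full conjecture would therefore follow from the absence of finite time singularities. We do not prove this, and we do not claim that the constant $\frac12$ is optimal. We also stress that these theorems concern (\ref{flow}), and not the flow of \cite F.

\subsection{Some consequences}

It is asked in \cite F whether the energy has critical points other than perfect connections. Part 1 of Theorem \ref{general}, applied to a stationary solution, answers the corresponding question for $\mathcal V$ in the positive case.

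\begin{corollary}
Every positive definite critical point of $\mathcal V$ is perfect.
\end{corollary}

A definite connection makes the unit sphere bundle of $E$ into a symplectic manifold \cite{FP1}, and a path of such connections gives cohomologous symplectic forms. Moser's theorem now gives the following.

\begin{corollary}
The symplectic Fano six-manifold of a half-pinched positive definite connection is symplectomorphic to $\CP^3$ or to the flag manifold $F(\C^3)$.
\end{corollary}

There is also a Riemannian consequence. For an oriented Riemannian four-manifold, the curvature of $\Lambda^+$ has components $G=W^++\Scal/12$ and $\Ric_0\colon\Lambda^+\to\Lambda^-$, and the matrix $F_i\wedge F_j$ is proportional to $G^2-\Ric_0^*\Ric_0$. When this is positive definite, the sign of the connection is that of $\det G$, as one sees by scaling $\Ric_0$ to zero.

\begin{corollary}
Suppose that $X$ has an orientation and a metric for which, at each point, $\det G>0$ and the eigenvalues of $G^2-\Ric_0^*\Ric_0$ are positive with ratios at most $4$. Then $X$ is diffeomorphic to $S^4$ or $\overline{\CP}^2$.
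\end{corollary}

The sign in Theorem \ref{main} is essential. Gromov and Thurston \cite{GT} construct branched covers of hyperbolic four-manifolds which have sectional curvatures arbitrarily close to $-1$ but admit no hyperbolic metric. The connection on $\Lambda^+$ is then negative definite with $Q$ arbitrarily close to $\Id$. Yet, as is explained in \cite[\S1]{F}, these manifolds carry no perfect connection.

\subsection{Earlier work and outline of the proof}

Fine and Panov \cite{FP2} proved the conjecture for connections invariant under a circle action. Fine, Krasnov and Panov \cite{FKP} studied another functional, whose critical points give Einstein metrics. They classified its positive critical points and proved short time existence for its gradient flow.

Equation (\ref{flow}) is a non-abelian version of the hypersymplectic flow of Fine and Yao \cite{FY1,FY2}, which was introduced to study Donaldson's conjecture on definite triples of symplectic forms \cite{D}. (A proof of that conjecture has recently been announced in \cite{O}; we do not use it.) Fine and Yao proved that their flow extends whilst the torsion is bounded, or satisfies an integral bound, and that it exists for all time when $Q$ is sufficiently close to the identity. Their convergence results assume further geometric bounds along the flow. Our evolution equations generalise theirs, and the blow-up argument in \S\ref{curvature} follows the plan of \cite{FY1}. The estimates in \S\S\ref{maximum}--\ref{gradient} appear to be new even for triples; see \S\ref{triples}.

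The proof has three parts. In \S\ref{maximum} we show that $\lambda_1$ obeys a maximum principle however large it is, and that positivity of the connection makes it decay. In \S\ref{gradient} we bound $\nabla Q$. Pinching enters only here: it supplies a weight with which to prove a gradient estimate for the linear heat equation. That estimate shows that $Q$ has small oscillation at a controlled scale, by an argument in the spirit of the regularity theory of harmonic maps into convex balls \cite{HKW}. In \S\ref{convergence} we bound the curvature of $g$. A bubble would be a gravitational instanton, and a holonomy argument shows that its periods vanish, which is impossible.

\section{A flow for definite connections}

In this section we compute the evolution of $Q$ and $g$ and prove short time existence. The numerical coefficients matter later, so we derive them from scratch.

\subsection{Notation}

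We write $\nabla$ for $A$ coupled to the Levi-Civita connection of $g$, and put $\Delta=\tr\nabla^2$ and $\Box=\del_t-\Delta$. Vectors and covectors are identified by $g$. Frames of $E$ are always oriented and orthonormal. In this section repeated indices are summed, not counting those on the eigenvalues $\lambda_i$.

Let $\sigma=\pm1$ be the sign of $A$, and put
\[
\omega=-\sigma F_A,\qquad \Sigma=Q^{-1/2}\omega,\qquad J_i\alpha=*(\alpha\wedge\Sigma_i).
\]
Then $\Sigma_i\wedge\Sigma_j=2\delta_{ij}\mu$, so the $J_i$ are anti-commuting orthogonal almost complex structures with $\Sigma_i(\alpha,\beta)=(J_i\alpha,\beta)$. On the unit sphere, in a frame $\Sigma_i$ of $\Lambda^+$ with $J_1J_2=J_3$, the curvature is $F_i=-\Sigma_i$ (see the proof of Lemma \ref{S}). Our choice of sign therefore gives
\begin{equation}\label{quat}
J_iJ_j=-\delta_{ij}+\varepsilon_{ijk}J_k,\qquad
\alpha\wedge\Sigma_i=-*J_i\alpha,\qquad
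\alpha\wedge\beta\wedge\Sigma_i=(J_i\alpha,\beta)\mu .
\end{equation}
Next, put
\[
P=Q^{-1/2}(\nabla Q)Q^{-1/2},\qquad T_i=J_aP_{ia}.
\]
The matrix of 1-forms $P$ is symmetric and trace-free, so $J_iT_i=0$. Applying $J_j$ to this identity, and using the triangle inequality, we find
\begin{equation}\label{Tfacts}
T_j=\varepsilon_{jab}J_bT_a,\qquad |T|^2\geq\tfrac32|T_1|^2 .
\end{equation}
By the Bianchi identity, $Q\,\diff_A^*(Q^{-1}\omega)=*(\nabla Q\,Q^{-1}\wedge\omega)=Q^{1/2}T$. Writing $\tau=Q^{1/2}T$, the flow reads
\[
\del_tA=-\sigma\tau,\qquad \del_t\omega=\diff_A\tau .
\]

\subsection{The evolution of $Q$}

\begin{proposition}\label{Qevol}
Along the flow, $\del_t\mu=\frac13|T|^2\mu$ and
\begin{equation}\label{boxQ}
\left(Q^{-1/2}(\Box Q)Q^{-1/2}\right)_{ik}
=(T_i,T_k)-(P_{ia},P_{ka})-\tfrac13|T|^2\delta_{ik}
+2\sigma\left(3Q^{-1}-\tr (Q^{-1})\Id\right)_{ik}.
\end{equation}
\end{proposition}

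\begin{proof}
By (\ref{quat}), $T_i\wedge\Sigma_k=*P_{ik}+\varepsilon_{kbm}P_{ib}\wedge\Sigma_m$. Hence
\[
\tau_i\wedge\omega_k=*\nabla Q_{ik}+\varepsilon_{abm}Q_{ka}\nabla Q_{ib}\wedge\omega_m ,
\]
as one checks in a frame diagonalising $Q$ at a point, using $\det Q=1$. Apply $\diff_A$ to obtain
\[
\del_t\omega_i\wedge\omega_k=(\Delta Q)_{ik}\,\mu
+\varepsilon_{abm}\nabla Q_{ka}\wedge\nabla Q_{ib}\wedge\omega_m
+\varepsilon_{abm}Q_{ka}[F_A,Q]_{ib}\wedge\omega_m .
\]
Again take $Q$ diagonal at the point. By (\ref{quat}) the second term is
\[
\sqrt{\lambda_i\lambda_k}\,\varepsilon_{abm}(J_mP_{ka},P_{ib})\mu
=\sqrt{\lambda_i\lambda_k}\,\big((T_i,T_k)-(P_{ia},P_{ka})\big)\mu .
\]
For the third term, $[F_A,Q]_{ib}=(\lambda_b-\lambda_i)\varepsilon_{icb}F_c$ and $F_c\wedge\omega_m=-2\sigma\lambda_m\delta_{cm}\mu$. So it vanishes unless $i=k$, and for $i=k=1$ it equals
\[
2\sigma\lambda_1(2\lambda_2\lambda_3-\lambda_1\lambda_2-\lambda_1\lambda_3)\mu=2\sigma(3-\lambda_1\tr Q^{-1})\mu .
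\]
All three terms are symmetric in $i,k$, so their sum is $\frac12\del_t(\omega_i\wedge\omega_k)=\del_t(Q_{ik}\mu)$. Now take the trace against $Q^{-1}$. Since $\det Q=1$, we have $\tr(Q^{-1}\del_tQ)=0$ and $\tr(Q^{-1}\Delta Q)=|P|^2$. This gives $3\del_t\mu=|T|^2\mu$, and (\ref{boxQ}) follows.
\end{proof}

\subsection{The evolution of the metric}

Given an $E$-valued 2-form $\beta$, define a symmetric tensor $S(\beta)$ by $S(\beta)(\xi,\xi)=\beta_i(\xi,J_i\xi)$.

\begin{lemma}\label{S}
~
\begin{enumerate}
\item For any endomorphism $M$ of $E$, $S(M\Sigma)=(\tr M)g$.
\item For any variation of $A$, $\dot g=S(Q^{-1/2}\dot\omega)-(\dot\mu/\mu)g$.
\item Identify $E\cong\Lambda^+$ by $\Sigma$, and let $R$ be the curvature of the Levi-Civita connection on $\Lambda^+$. Then $S(R)=-\Ric$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a unit vector $\xi_0=\xi$, the vectors $\xi_0$ and $\xi_i=J_i\xi$ form an orthonormal basis. This gives part 1.

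For part 2, write $h=\dot g$. Then $\dot\Sigma_i=\frac12\Sigma_i(h\cdot,\cdot)+\frac12\Sigma_i(\cdot,h\cdot)+(M\Sigma)_i$ with $M$ skew. So
\[
S(\dot\Sigma)(\xi,\xi)=\tfrac12\big(3h(\xi,\xi)+h(\xi_i,\xi_i)\big)=h(\xi,\xi)+\tfrac12\tr h .
\]
Moreover $\dot\Sigma$ and $Q^{-1/2}\dot\omega$ differ by a trace-free endomorphism applied to $\Sigma$, and $\frac12\tr h=\dot\mu/\mu$.

For part 3, the self-dual part of the endomorphism $\Rm(u,v)=[\nabla_u,\nabla_v]-\nabla_{[u,v]}$ is $\frac12R_i(u,v)J_i$. Thus $R_1(u,v)=(\Rm(u,v)\xi_0,\xi_1)+(\Rm(u,v)\xi_2,\xi_3)$, and cyclically. In the sum $R_i(\xi_0,\xi_i)$ the first terms give $-\Ric(\xi,\xi)$ and the second terms cancel by the first Bianchi identity.
\end{proof}

\begin{proposition}\label{gevol}
Along the flow, for any unit vector $\xi$,
\begin{equation}\label{dtg}
(\del_tg+2\Ric)(\xi,\xi)=2\sigma\tr Q^{-1}+\tfrac12|P(\xi)|^2+|T(\xi)|^2-\tfrac13|T|^2 .
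\end{equation}
\end{proposition}

\begin{proof}
We can write $Q^{-1/2}\circ\nabla\circ Q^{1/2}=D+\frac12P$, where $D$ is a metric connection in $E$. The Bianchi identity becomes $\diff_D\Sigma=-\frac12P\wedge\Sigma=\frac12*T$. By (\ref{quat}) and (\ref{Tfacts}), $\varepsilon_{iab}T_a\wedge\Sigma_b=-*T_i$. So $\Sigma$ is closed for the metric connection $D+\frac12T\times$. This property characterises the Levi-Civita connection \cite[\S2.1]{F}. Hence
\begin{equation}\label{R}
R=F_D+\tfrac12\diff_DT+\tfrac14K,\qquad F_D=F'-\tfrac14P\wedge P,
\end{equation}
where $K_i=\frac12\varepsilon_{iab}T_a\wedge T_b$ and $F'$ is the skew part of $Q^{-1/2}F_AQ^{1/2}$. It follows that
\begin{equation}\label{dtomega}
Q^{-1/2}\del_t\omega=\diff_DT+\tfrac12P\wedge T=2R-2F'+\tfrac12P\wedge P-\tfrac12K+\tfrac12P\wedge T .
\end{equation}

We apply $S$ to each term. When $Q$ is diagonal, $F'_1=-\frac\sigma2\lambda_1(\lambda_2+\lambda_3)\Sigma_1$, and cyclically. So $S(F')=-\sigma(\tr Q^{-1})g$. For the remaining terms, note that a skew matrix $M$ corresponds to the vector with components $-\frac12\varepsilon_{cab}M_{ab}$, and that $\alpha(J_i\xi)=-(J_i\alpha)(\xi)$. Put $y=P_{ak}(\xi)\,(J_aT_k)(\xi)$. Using $J_aT_k=-P_{ka}+\varepsilon_{abc}J_cP_{kb}$ and (\ref{Tfacts}),
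\begin{align*}
S(P\wedge P)(\xi,\xi)&=\varepsilon_{abc}P_{ak}(\xi)\,(J_cP_{kb})(\xi)=y+|P(\xi)|^2,\\
S(K)(\xi,\xi)&=-\varepsilon_{abi}T_a(\xi)\,(J_iT_b)(\xi)=-|T(\xi)|^2,\\
S(P\wedge T)(\xi,\xi)&=-y+|T(\xi)|^2 .
\end{align*}
The terms in $y$ cancel in (\ref{dtomega}). The result follows from Lemma \ref{S} and $\del_t\mu=\frac13|T|^2\mu$.
\end{proof}

We record two by-products. The connection $A$ differs from the Levi-Civita connection on $\Lambda^+$ by a term linear in $\nabla Q$. Hence \emph{$\nabla\omega$ is linear in $\nabla Q$}, with coefficients depending smoothly on $Q$ and $\omega$. Also, since $\tr\del_tg=\frac23|T|^2$, the trace of (\ref{dtg}) gives
\begin{equation}\label{scal}
\Scal=4\sigma\tr Q^{-1}+\tfrac14|P|^2-\tfrac12|T|^2 .
\end{equation}

\subsection{Short time existence and uniqueness}

\begin{proposition}\label{short}
For any definite connection $A_0$, of either sign, (\ref{flow}) has a smooth solution starting at $A_0$ for a short time. It is unique on its interval of existence.
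\end{proposition}

\begin{proof}
We use DeTurck's trick \cite{DeT}, as in \cite F. Let $g_0$, $\Gamma_0$ and $\nabla^0$ be the metric, Christoffel symbols and covariant derivative determined by $A_0$. For $A=A_0+a$, put
\[
W^r=g^{pq}(\Gamma-\Gamma_0)^r_{pq},\qquad \phi=g^{pq}\nabla^0_pa_q ,
\]
and consider the second order quasilinear system
\begin{equation}\label{adjusted}
\del_tA=Q\,\diff_A^*(Q^{-1}F_A)+\iota_WF_A+\diff_A\phi .
\end{equation}

We compute its symbol at $A_0$, replacing each derivative by a unit covector $\xi$. Write a variation of $A$ as $-\sigma Q^{1/2}b$, where
\[
b_i=f_i\xi+m_{ij}J_j\xi,\qquad m_{ij}=s_{ij}+v_0\delta_{ij}+\varepsilon_{ikj}v_k,
\]
and $s$ is symmetric and trace-free. Then $Q^{-1/2}\delta\omega=\xi\wedge b$, so (\ref{defQ}) and (\ref{quat}) give $\delta\mu=v_0\mu$ and $Q^{-1/2}(\delta Q)Q^{-1/2}=s$. By Lemma \ref{S},
\[
\delta g(\eta,\eta)=2\xi(\eta)V(\eta)+s_{ij}(J_i\xi)(\eta)(J_j\xi)(\eta),\qquad\text{where } V=v_0\xi+v_kJ_k\xi .
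\]
Hence $\delta W=\delta g(\xi,\cdot)-\frac12(\tr\delta g)\xi=V$. After removing the factor $-\sigma Q^{1/2}$, the three terms of (\ref{adjusted}) contribute $s_{ij}J_j\xi$, $J_iV$ and $f_i\xi$. So the symbol is $(f_i,m_{ij})\mapsto(f_i-v_i,m_{ij})$. This is positive definite, because $|m|^2\geq2(v_1^2+v_2^2+v_3^2)$. Thus (\ref{adjusted}) is strongly parabolic for $a$ small in $C^1$, and has a unique short time solution.

The last two terms of (\ref{adjusted}) are the Lie derivative of $A$ along an infinitesimal bundle isometry of $E$. Integrating this time-dependent vector field converts the solution into one of (\ref{flow}).

Conversely, let $A(t)$ solve (\ref{flow}). Solve the harmonic map heat flow $(X,g(t))\to(X,g_0)$ starting at the identity, and lift the resulting diffeomorphisms to bundle isometries. Pushing $A$ forward gives a solution $A'$ of (\ref{adjusted}) with $\phi$ replaced by some known section $\phi'$. If $u$ is a path of gauge transformations covering the identity, then $u^*A'$ has the same metric as $A'$, and it solves (\ref{adjusted}) provided
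\[
u^{-1}\del_tu=g^{pq}\nabla^0_p(u^*A'-A_0)_q-u^{-1}\phi' u .
\]
This is a semilinear heat equation for $u$, which we solve with $u(0)=\Id$. So, for a short time, every solution of (\ref{flow}) comes from the unique solution of (\ref{adjusted}) by the procedure of the previous paragraph. This proves uniqueness.
\end{proof}

\section{Maximum principles for $Q$}\label{maximum}

From now until \S\ref{triples}, $A(t)$ is a \emph{positive} definite solution of (\ref{flow}), and $\Lambda$ is the maximum of $\lambda_1$ at time zero.

\subsection{The largest eigenvalue}

The function $\lambda_1$ need not be smooth, so we work with barriers. Fix a point $(x_0,t_0)$ and a frame diagonalising $Q$ there. For $j=2,3$, put
\[
\kappa_j=\frac{\lambda_1+\lambda_j}{\lambda_1-\lambda_j}
\]
if $\lambda_j<\lambda_1$. If $\lambda_j=\lambda_1$, let $\kappa_j$ be any number greater than $1$.

\begin{lemma}\label{barrier}
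There is a smooth function $\ell\leq\lambda_1$ near $(x_0,t_0)$ such that, at this point, $\ell=\lambda_1$, $\nabla\ell=\ell P_{11}$ and
\[
\frac{\Box\ell}{\ell}\leq|T_1|^2-\frac13|T|^2-|P_{11}|^2-\sum_{j=2,3}\kappa_j|P_{1j}|^2-6\,\frac{\ell-1}{\ell}.
\]
\end{lemma}

\begin{proof}
Put $d_j=2\lambda_j/(\kappa_j-1)$, so that $d_j\geq\lambda_1-\lambda_j$, and put $\beta_j=\nabla Q_{1j}/d_j$. Choose a time-independent local unit section $v$ of $E$ with $v=e_1$ and $\nabla v=\beta_2e_2+\beta_3e_3$ at $(x_0,t_0)$. Let $\ell=(Qv,v)$. At the point, $\nabla\ell=\nabla Q_{11}$ and $\del_t\ell=\del_tQ_{11}$. Since $(v,\Delta v)=-|\nabla v|^2$,
\[
\Delta\ell-(\Delta Q)_{11}=\sum_{j=2,3}\Big(4(\nabla Q_{1j},\beta_j)-2(\lambda_1-\lambda_j)|\beta_j|^2\Big)\geq\lambda_1\sum_{j=2,3}(\kappa_j-1)|P_{1j}|^2 .
\]
Now use (\ref{boxQ}) and $\tr Q^{-1}\geq3$.
\end{proof}

\begin{proposition}\label{decay}
For all $t<\tmax$, $\max_X\lambda_1-1\leq(\Lambda-1)e^{-6t}$.
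\end{proposition}

\begin{proof}
Let $\epsilon>0$, and suppose that $e^{6t}(\lambda_1-1)-\epsilon t$ attains its maximum over $X\times[0,t_1]$ at a point with $t_0>0$. Then $e^{6t}(\ell-1)-\epsilon t$ has a local maximum there too. So $P_{11}=0$ and $\Box\ell>-6(\ell-1)$. On the other hand, (\ref{Tfacts}) gives
\begin{equation}\label{key}
|T_1|^2-\tfrac13|T|^2\leq\tfrac12|T_1|^2=\tfrac12|J_2P_{12}+J_3P_{13}|^2\leq|P_{12}|^2+|P_{13}|^2 .
\end{equation}
By Lemma \ref{barrier}, $\Box\ell\leq-6(\ell-1)$, a contradiction. So the maximum is at time zero, and we let $\epsilon\to0$.
\end{proof}

In particular the eigenvalues of $Q$ stay in $[\Lambda^{-2},\Lambda]$. So $|P|$ is uniformly comparable to $|\nabla Q|$, $|T|$ is uniformly comparable to $|\del_tA|$, and $|F_A|$ is bounded.

\subsection{Pinching gives a weight}

The only negative term in (\ref{dtg}) is $-\frac13|T|^2$. The following definition describes what is needed to compensate for it.

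\begin{definition}
A \emph{weight} on a time interval $I$ is a bounded continuous function $\rho$ on $X\times I$ such that, for some constant $\delta>0$,
\begin{equation}\label{weight}
\Box\rho\geq\tfrac16|T|^2+(1+\delta)|\nabla\rho|^2
\end{equation}
in the barrier sense. This means that near each point there is a function $\bar\rho\geq\rho$, of class $C^2$ in space and $C^1$ in time, which equals $\rho$ and satisfies (\ref{weight}) at that point.
\end{definition}

\begin{proposition}\label{pinchweight}
If $\max_X\lambda_1<4^{2/3}$ at time $t_1$, then $\rho=\log(4-\lambda_1^{3/2})$ is a weight on $[t_1,\tmax)$.
\end{proposition}

\begin{proof}
Put $z=\lambda_1^{3/2}$. By Proposition \ref{decay}, applied from time $t_1$, we have $1\leq z\leq z_0$ for a constant $z_0<4$. Fix a point, take $\ell$ as in Lemma \ref{barrier}, and set $w=4-\ell^{3/2}\geq4-z$. Write
\[
N=\tfrac43|P_{11}|^2+\kappa_2|P_{12}|^2+\kappa_3|P_{13}|^2 .
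\]
At the point, $\Box w=-\frac32z\,\Box\ell/\ell+\frac34z|P_{11}|^2$. By Lemma \ref{barrier} and then (\ref{Tfacts}),
\begin{align}
\Box w-\tfrac16|T|^2w&\geq\tfrac23(z-1)|T|^2-\tfrac32z|T_1|^2+\tfrac32zN+\tfrac14z|P_{11}|^2\notag\\
&\geq-\tfrac12(z+2)|T_1|^2+\tfrac32zN+\tfrac14z|P_{11}|^2.\label{w}
\end{align}

By Cauchy--Schwarz, $|T_1|^2\leq(\frac34+\kappa_2^{-1}+\kappa_3^{-1})N$. The geometric mean of $\lambda_1/\lambda_2$ and $\lambda_1/\lambda_3$ is $z$, and $\tanh$ is concave on $[0,\infty)$, so
\[
\sum_{j=2,3}\frac{\lambda_1-\lambda_j}{\lambda_1+\lambda_j}=\sum_{j=2,3}\tanh\Big(\frac12\log\frac{\lambda_1}{\lambda_j}\Big)\leq2\,\frac{z-1}{z+1}.
\]
Moreover,
\[
\frac{3z}{z+2}-2\,\frac{z-1}{z+1}-\frac34=\frac{z^2-5z+10}{4(z+1)(z+2)}>0 .
\]
Taking $\kappa_j$ large whenever $\lambda_j=\lambda_1$, we conclude that $(z+2)|T_1|^2\leq3zN$.

Finally, $|\nabla w|^2=\frac94z^2|P_{11}|^2\leq9z|P_{11}|^2$. So (\ref{w}) gives $\Box w\geq\frac16|T|^2w+\frac1{36}|\nabla w|^2$. Hence $\bar\rho=\log w$ satisfies (\ref{weight}) with $\delta=(4-z_0)/36$.
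\end{proof}

\subsection{A family of subsolutions}

We will need a strict subsolution measuring the distance from $Q$ to an arbitrary centre. No pinching is required for this. Put $L=\Lambda^6$ and fix an integer $k\geq L+2$. For a positive self-adjoint endomorphism $H$ of $E$, define
\[
\Theta(H,Q)=(\det H)^{k/3}\,\tr\left((H^{-1}Q)^k\right)-3 .
\]
This is smooth, non-negative (since $\det Q=1$), and zero when $H=Q$. It follows that if the eigenvalues of $H$ lie in $[\Lambda^{-2},\Lambda]$, then
\begin{equation}\label{Thetafacts}
\Theta\leq C|Q-H|,\qquad|\nabla\Theta|^2\leq C\,\Theta\left(|\nabla Q|^2+|\nabla H|^2\right),
\end{equation}
with $C$ depending only on $\Lambda$.

\begin{proposition}\label{sub}
Suppose that $\Box H=0$ and that the eigenvalues of $H$ lie in $[\Lambda^{-2},\Lambda]$. There are constants $c,C>0$, depending only on $\Lambda$, such that
\[
\Box\,\Theta(H,Q)\leq-c|\nabla Q|^2+C\left(1+|\nabla H|^2\right).
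\]
\end{proposition}

\begin{proof}
At a given point, choose a frame diagonalising $G=(\det H)^{1/3}Q^{1/2}H^{-1}Q^{1/2}$. Its eigenvalues $\nu_1\geq\nu_2\geq\nu_3$ have product $1$, and $\nu_1\leq L\nu_3$. Put $m_i=\nu_i^k$. Replacing $Q$ by $Q^{1/2}(\Id+M)Q^{1/2}$ changes $\Theta$ by
\[
k\tr(G^kM)+\frac k2\sum_{p=1}^{k-1}\tr(G^pMG^{k-p}M)+O(|M|^3).
\]
The chain rule and (\ref{boxQ}) therefore give
\[
\Box\Theta\leq k\Big(\sum_im_ix_i-\sum_{i,j}c_{ij}|P_{ij}|^2\Big)+C\left(1+|\nabla H||\nabla Q|+|\nabla H|^2\right),
\]
where
\[
x_i=|T_i|^2-\tfrac13|T|^2,\qquad c_{ij}=\tfrac12(m_i+m_j)+\sum_{p=1}^{k-1}\nu_i^p\nu_j^{k-p}.
\]
It suffices to show that the first bracket is at most $-c|P|^2$. Note that
\begin{equation}\label{cij}
c_{ii}=km_i,\qquad 2c_{ij}\geq(1+2L^{-1})m_i+km_j\quad\text{for }i<j .
\end{equation}

Since $\sum x_i=0$, we have $\sum m_ix_i=(m_1-m_2)x_1-(m_2-m_3)x_3$. By (\ref{Tfacts}) and the definition of $T$,
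\begin{align*}
x_1&\leq\tfrac12|T_1|^2\leq L|P_{11}|^2+(1+L^{-1})\left(|P_{12}|^2+|P_{13}|^2\right),\\
-x_3&\leq\tfrac13\left(|T_1|^2+|T_2|^2\right)\leq|P_{11}|^2+|P_{22}|^2+2|P_{12}|^2+|P_{13}|^2+|P_{23}|^2 .
\end{align*}
Hence
\begin{multline*}
\sum m_ix_i\leq Lm_1|P_{11}|^2+m_2|P_{22}|^2+\left((1+L^{-1})m_1+2m_2\right)|P_{12}|^2\\
+(1+L^{-1})m_1|P_{13}|^2+m_2|P_{23}|^2 .
\end{multline*}
Each coefficient here, including the zero coefficient of $|P_{33}|^2$, is smaller than the corresponding one in (\ref{cij}) by at least $m_3\geq L^{-k}$.
\end{proof}

\section{The gradient estimate}\label{gradient}

In this section we suppose that $\rho$ is a weight on an interval $[s_0,t_0]$ of length at most $1$. Constants $c,C>0$ depend only on $\Lambda$, $\delta$ and $\sup|\rho|$. In particular they do not depend on the curvature or injectivity radius of $g$. The goal is the following estimate.

\begin{theorem}\label{gradQ}
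At time $t_0$, $|\nabla Q|^2\leq C/(t_0-s_0)$.
\end{theorem}

\subsection{The linear heat equation}

Let $H$ be a time-dependent self-adjoint endomorphism of $E$. In the Bochner formula for $\Box|\nabla H|^2$, the metric contributes $-(\del_tg+2\Ric)(\nabla H,\nabla H)$, which is at most $\frac13|T|^2|\nabla H|^2$ by (\ref{dtg}). The connection contributes contractions of $F_A\otimes\nabla H\otimes\nabla H$ and of $\del_tA\otimes H\otimes\nabla H$; there is no term in $\diff_A^*F_A$, which vanishes by self-duality. Thus
\begin{equation}\label{bochner}
\Box|\nabla H|^2\leq-2|\nabla^2H|^2+2(\nabla\Box H,\nabla H)+\left(\tfrac13|T|^2+C\right)|\nabla H|^2+C|\nabla Q||H||\nabla H| .
\end{equation}
By (\ref{boxQ}), and because $\nabla\omega$ is linear in $\nabla Q$, we have $|\nabla\Box Q|\leq C|\nabla Q|(|\nabla^2Q|+|\nabla Q|^2+1)$. So taking $H=Q$ gives
\begin{equation}\label{bochnerQ}
\Box|\nabla Q|^2\leq-|\nabla^2Q|^2+C\left(|\nabla Q|^4+|\nabla Q|^2\right).
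\end{equation}

\begin{proposition}\label{heat}
If $\Box H=0$ on $[s,t_0]\subset[s_0,t_0]$, then $|\nabla H|^2\leq C\sup|H(s)|^2/(t-s)$. The same holds for functions, viewed as multiples of the identity.
\end{proposition}

\begin{proof}
By scaling and the maximum principle we may assume that $|H|\leq1$. Put $f=|\nabla H|$. Where $f\geq1$, (\ref{bochner}) and Kato's inequality give
\[
\Box\log f\leq|\nabla\log f|^2+\tfrac16|T|^2+C+C|\nabla Q| .
\]
Let $\chi=|H|^2+\Theta(\Id,Q)$. This is bounded and, by Proposition \ref{sub},
\[
\Box\chi\leq-c\left(f^2+|\nabla Q|^2\right)+C,\qquad|\nabla\chi|^2\leq C\left(f^2+|\nabla Q|^2\right).
\]

For $0<\gamma\leq1$, consider a point where $(t-s)^{1/2}f\,e^{\gamma\chi-\rho}$ is maximal. Since $\chi$ and $\rho$ are bounded, it is enough to bound $(t-s)f^2$ at this point. We may assume that $t>s$ and $f\geq1$ there. It is still a local maximum when $\rho$ is replaced by its barrier $\bar\rho$. So $\nabla\log f=\nabla\bar\rho-\gamma\nabla\chi$, and
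\[
|\nabla\log f|^2\leq(1+\delta)|\nabla\bar\rho|^2+(1+\delta^{-1})\gamma^2|\nabla\chi|^2 .
\]
Apply $\Box$ to the logarithm of the quantity being maximised. By (\ref{weight}), the terms in $|T|^2$ and $|\nabla\bar\rho|^2$ cancel, leaving
\[
0\leq\frac1{2(t-s)}+C+C|\nabla Q|-(c\gamma-C\gamma^2)\left(f^2+|\nabla Q|^2\right).
\]
Fix $\gamma$ with $C\gamma\leq c/2$. Absorbing the term linear in $|\nabla Q|$ gives $(t-s)f^2\leq C$.
\end{proof}

\subsection{Small oscillation and the bound on $\nabla Q$}

\begin{proof}[Proof of Theorem \ref{gradQ}]
Fix $x_0\in X$. Let $0<\epsilon\leq\frac12$ be a number to be chosen. Until it is chosen, constants do not depend on it.

\emph{Step 1: choosing a scale.} We have $|\Box Q|\leq C(1+|\nabla Q|^2)$. So, by Proposition \ref{sub}, there are constants $C_1,C_2$ for which
\[
\psi=C_1\Theta(\Id,Q)-C_2(t-s_0)
\]
satisfies $\Box\psi\leq-|\Box Q|$ and $|\psi|\leq C$.

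Put $s_j=t_0-\epsilon^j(t_0-s_0)$. Let $h_j$ and $H_j$ solve the heat equation on $[s_j,t_0]$, with initial values $\psi(s_j)$ and $Q(s_j)$ respectively. By the maximum principle, $|h_j|\leq C$, the eigenvalues of $H_j$ lie in $[\Lambda^{-2},\Lambda]$, and
\begin{equation}\label{QH}
|Q-H_j|\leq h_j-\psi .
\end{equation}
In particular $h_j\geq\psi$, and so $h_j\geq h_{j+1}$ on $[s_{j+1},t_0]$. The sequence $h_j(x_0,t_0)$ is thus decreasing and bounded. So for some $j\leq C/\epsilon$, the function $u=h_j-h_{j+1}$ satisfies
\[
\Box u=0,\qquad 0\leq u\leq C,\qquad u(x_0,t_0)\leq\epsilon .
\]
Fix this $j$, and put $r^2=t_0-s_{j+1}$ and $\Theta=\Theta(H_j,Q)$. Note that $r^2\leq\epsilon$.

\emph{Step 2: small oscillation.} On $[s_{j+1},t_0]$ we have $t-s_j\geq r^2/2\epsilon$. Propositions \ref{heat} and \ref{sub} give
\begin{equation}\label{boxTheta}
|\nabla H_j|^2\leq C\epsilon r^{-2},\qquad\Box\Theta\leq-c|\nabla Q|^2+C\epsilon r^{-2}.
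\end{equation}
At time $s_{j+1}$, (\ref{Thetafacts}) and (\ref{QH}) give $\Theta\leq Cu$. By the maximum principle, $\Theta\leq C(u+\epsilon)$ on $[s_{j+1},t_0]$. Consider the set
\[
\Omega=\left\{(x,t): u(x,t)<2\epsilon,\ \ t_0-\tfrac12r^2<t\leq t_0\right\}.
\]
It contains $(x_0,t_0)$. On $\Omega$ we have $\Theta\leq C\epsilon$ and, by Proposition \ref{heat}, $|\nabla u|^2\leq Cr^{-2}$.

\emph{Step 3: a Bernstein estimate on $\Omega$.} Put $p=|\nabla Q|^2$, $b=\Theta+\sqrt\epsilon$ and $Z=bp$. On $\Omega$ we have $\sqrt\epsilon\leq b\leq C\sqrt\epsilon$ and, by (\ref{Thetafacts}),
\[
2|\nabla\Theta||\nabla p|\leq b|\nabla^2Q|^2+4b^{-1}p|\nabla\Theta|^2\leq b|\nabla^2Q|^2+C\sqrt\epsilon\,p\,(p+r^{-2}).
\]
Together with (\ref{bochnerQ}) and (\ref{boxTheta}), this gives
\[
\Box Z\leq-(c-C\sqrt\epsilon)p^2+Cr^{-2}p .
\]
Now fix $\epsilon$ so small that $C\sqrt\epsilon\leq c/2$ and $b\leq1$. Then $\Box Z\leq-\frac c4Z^2+C_3r^{-4}$ on $\Omega$, for a constant $C_3$.

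We compare $Z$ with
\[
\bar Z=M\left(\frac{1}{r^2(2\epsilon-u)^2}+\frac1{t-t_0+r^2/2}\right).
\]
Since $\Box u=0$ and $|\nabla u|^2\leq Cr^{-2}$, we have $\Box\bar Z\geq-CM^{-1}\bar Z^2$. Also $\bar Z\geq Mr^{-2}$. So for a large constant $M$,
\[
\Box\bar Z>-\tfrac c4\bar Z^2+C_3r^{-4}.
\]
As $\bar Z$ tends to infinity at the parabolic boundary of $\Omega$, the maximum principle gives $Z\leq\bar Z$. In particular,
\[
\sqrt\epsilon\,|\nabla Q|^2(x_0,t_0)\leq M(\epsilon^{-2}+2)r^{-2}.
\]
Since $r^2=\epsilon^{j+1}(t_0-s_0)$ and $j\leq C/\epsilon$, this is the required estimate.
\end{proof}

\section{Long time existence and convergence}\label{convergence}

In this section we complete the proof of Theorem \ref{general}. Constants may now depend on $A_0$, but not on time.

\subsection{Decay of the gradient}

\begin{lemma}\label{graddecay}
Suppose that $\tmax=\infty$, or that there is a weight on some interval $[t_1,\tmax)$. Then
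\begin{equation}\label{hyp}
|Q-\Id|+|\nabla Q|\leq Ce^{-6t}\qquad\text{for all }t<\tmax .
\end{equation}
\end{lemma}

\begin{proof}
The bound on $q=Q-\Id$ follows from Proposition \ref{decay} and $\det Q=1$. If $\tmax=\infty$, then Propositions \ref{decay} and \ref{pinchweight} provide a weight on some $[t_1,\infty)$. So in either case $\nabla Q$ is bounded, by Theorem \ref{gradQ}. This suffices when $\tmax<\infty$.

When $\tmax=\infty$, (\ref{bochnerQ}) gives $\Box|\nabla Q|^2\leq C_1|\nabla Q|^2$. By (\ref{boxQ}), $|\Box Q|\leq C(|\nabla Q|^2+|q|)$. Hence $\Box|q|^2\leq-|\nabla Q|^2+C|q|^2$ for large $t$. The function $Z=|\nabla Q|^2+(C_1+13)|q|^2$ then satisfies $\Box Z\leq-13Z+Ce^{-12t}$, and so $Z\leq Ce^{-12t}$.
\end{proof}

\subsection{Bounding the curvature of the metric}\label{curvature}

We use two results from the literature. The first is G.~Chen's extension of Perelman's non-collapsing theorem.

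\begin{theorem}[\cite{C}; see also {\cite[\S6]{FY1}}]\label{chen}
Suppose that $\del_tg=-2\Ric+B$ on a compact $n$-manifold over a finite interval $[0,s)$, with $|B|$ bounded. Then there are $\kappa,r_0>0$ such that, at every time, each ball of radius $r<r_0$ on which $\Scal\leq r^{-2}$ has volume at least $\kappa r^n$.
\end{theorem}

\begin{theorem}[\cite{CN,BKN,Kro}]\label{ALE}
Let $Y$ be a complete non-flat hyperk\"ahler four-manifold with Euclidean volume growth. Then $Y$ contains a 2-sphere over which at least one of the three K\"ahler forms has non-zero integral.
\end{theorem}

In Theorem \ref{ALE}, the curvature of $Y$ is in $L^2$ by Cheeger--Naber \cite{CN}, so $Y$ is asymptotically locally Euclidean by Bando--Kasue--Nakajima \cite{BKN}. Kronheimer \cite{Kro} shows that $Y$ is then diffeomorphic to the minimal resolution of some $\C^2/\Gamma$, and that the three periods do not all vanish on any class of square $-2$. The group $\Gamma$ is non-trivial by Bishop--Gromov, so there is an exceptional sphere.

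\begin{proposition}\label{curvbound}
If (\ref{hyp}) holds, then $U=(\Rm,\nabla^2Q)$ and each of its covariant derivatives is bounded on $X\times[0,\tmax)$.
\end{proposition}

\begin{proof}
\emph{Step 1: non-collapsing.} By (\ref{dtg}) and (\ref{hyp}), $\del_tg=-2\Ric+6g+B$ with $|B|\leq Ce^{-6t}$. Put $\tilde g=e^{-6t}g$ and $\tilde t=(1-e^{-6t})/6$. Then
\[
\del_{\tilde t}\,\tilde g=-2\Ric(\tilde g)+B,\qquad|B|_{\tilde g}=e^{6t}|B|_g\leq C,\qquad\tilde t<\tfrac16 .
\]
So Theorem \ref{chen} applies to $\tilde g$, even when $\tmax=\infty$. By (\ref{scal}), the scalar curvature of $g$ is bounded. Scaling back, there are $\kappa,r_1>0$ such that
\begin{equation}\label{noncollapse}
\Vol_{g(t)}B(x,r)\geq\kappa r^4\qquad\text{for all }x\in X,\ r<r_1,\ t<\tmax .
\end{equation}

\emph{Step 2: derivative estimates.} Assign degree $1$ to $\nabla Q$ and degree $i+2$ to $\nabla^iU$. Recall that $\nabla\omega$ and $\del_tA$ are linear in $\nabla Q$, and that $\Box Q$ and $\del_tg+2\Ric$ are polynomials of degree two in $\nabla Q$. Differentiating and commuting derivatives, $\Box\nabla^jU$ is a polynomial of degree at most $j+4$ in $\nabla Q,U,\dots,\nabla^{j+1}U$. Its coefficients are smooth in $Q$ and $\omega$, and hence bounded.

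Suppose that $M\geq1$ and $|U|\leq M$ on $X\times[t-M^{-1},t]$. Rescale the metric and time by $M$. If $U,\dots,\nabla^{j-1}U$ are bounded on some interval, then counting degrees shows that on that interval
\[
\Box|\nabla^jU|^2\leq-|\nabla^{j+1}U|^2+C\left(1+|\nabla^jU|^2\right).
\]
As in Shi's estimates, we apply the maximum principle inductively to $s|\nabla^jU|^2+C'|\nabla^{j-1}U|^2$, where $s$ is the time elapsed since the start of the interval and $C'$ is large, shortening the interval at each stage. In the original scale this gives
\begin{equation}\label{shi}
|\nabla^jU|\leq C_jM^{1+j/2}\qquad\text{at time }t .
\end{equation}
So it remains to bound $U$.

\emph{Step 3: blowing up.} Suppose that $U$ is unbounded. Choose points $(x_n,t_n)$ such that $M_n=|U|(x_n,t_n)$ is the maximum of $|U|$ over $X\times[0,t_n]$, and $M_n\to\infty$. Put $g_n=M_ng(t_n)$. By (\ref{noncollapse}) and (\ref{shi}), a subsequence of $(X,g_n,x_n)$ converges smoothly to a complete pointed manifold $(Y_0,g_\infty,x_\infty)$ with Euclidean volume growth.

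Taylor's formula along geodesics gives, for any tensor $V$,
\begin{equation}\label{interp}
\sup|\nabla V|^2\leq C\sup|V|\,\sup|\nabla^2V|,
\end{equation}
with $C$ independent of the metric. Measured by $g_n$, $\nabla Q$ tends to zero and $\nabla^3Q$ is bounded, so $\nabla^2Q$ tends to zero. Hence $|\Rm|(x_\infty)=1$. Also $|F_A|_{g_n}=O(M_n^{-1})$, so (\ref{R}) shows that $\Lambda^+$ is flat over $Y_0$. The universal cover $Y$ of $Y_0$ is therefore hyperk\"ahler, complete and non-flat, with Euclidean volume growth. Let $S\subset Y$ be the sphere given by Theorem \ref{ALE}.

\emph{Step 4: the periods vanish.} Let $\mathbb D$ be the closed unit disc, and take a smooth map $\mathbb D\to S$ of degree one which collapses $\del\mathbb D$ to a point. Composing with $Y\to Y_0$ and with the embeddings which define the convergence, we obtain maps $f_n\colon\mathbb D\to X$, constant on $\del\mathbb D$.

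Trivialise $f_n^*E$ by radial parallel transport for $A(t_n)$. The curvature $F_n$ of the pulled back connection is $O(M_n^{-1})$, and hence so is its connection form $a_n$ in this gauge. The holonomy around $\del\mathbb D$ is thus $\Id-\int_{\del\mathbb D}a_n+O(M_n^{-2})$. But this holonomy is trivial, since $f_n$ is constant on $\del\mathbb D$. By Stokes' theorem,
\begin{equation}\label{period}
\int_{\mathbb D}F_n=\int_{\del\mathbb D}a_n+\int_{\mathbb D}a_n\wedge a_n=O(M_n^{-2}).
\end{equation}

On the other hand, $M_n\Sigma$ identifies $E$ with the self-dual forms of $g_n$, and under this identification $A(t_n)$ differs from the Levi-Civita connection by $O(|\nabla Q|_{g_n})\to0$. So, along a subsequence, the radial frames converge to a parallel frame of $\Lambda^+$, that is, to a hyperk\"ahler triple $\Sigma^\infty$ on $Y$. In these frames $Q$ converges along a further subsequence to a constant invertible matrix $Q_\infty$. Thus $M_nF_n$ converges uniformly on $\mathbb D$ to the pull-back of $-Q_\infty^{1/2}\Sigma^\infty$. Multiplying (\ref{period}) by $M_n$ gives $\int_S\Sigma_i^\infty=0$ for $i=1,2,3$. This contradicts the choice of $S$.
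\end{proof}

\subsection{Convergence of the flow}

\begin{proposition}\label{conv}
If (\ref{hyp}) holds, then $\tmax=\infty$ and $A(t)$ converges exponentially fast in $C^\infty$ to a perfect connection.
\end{proposition}

\begin{proof}
By Proposition \ref{curvbound}, all derivatives of $Q$ are bounded. Interpolating with (\ref{hyp}) by means of (\ref{interp}) gives $|\nabla^jQ|\leq C_je^{-5t}$ for every $j\geq1$. Now $\del_tA$ is linear in $\nabla Q$, and $\del_tg$ is linear in $\diff_A\del_tA$ by Lemma \ref{S}. So these tensors and all their covariant derivatives are $O(e^{-5t})$.

Integrating in time, the metrics $g(t)$ are uniformly equivalent and, by induction on the number of derivatives, the same decay holds with respect to a fixed background. Hence $g(t)$ and $A(t)$ converge smoothly as $t\to\tmax$. The limit of $A(t)$ is definite by (\ref{defQ}), because the limit of $g(t)$ is a metric and $Q\geq\Lambda^{-2}\Id$. If $\tmax$ were finite, Proposition \ref{short} would continue the flow. So $\tmax=\infty$, and the limit has $Q=\Id$ by (\ref{hyp}).
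\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Part 1 is Proposition \ref{decay}. Part 2 follows from Lemma \ref{graddecay} and Proposition \ref{conv}.

If $\tmax<\infty$, the same two results show that there is no weight on any interval $[t_1,\tmax)$. By Proposition \ref{pinchweight}, $\max_X\lambda_1\geq4^{2/3}$ for every $t<\tmax$. With part 1, this gives the bound on $\tmax$. Finally, the function $\rho(t)=\frac16\int_0^t\max_X|T|^2$ satisfies (\ref{weight}), so it must be unbounded.
\end{proof}

\section{The flow for definite triples}\label{triples}

We close by noting what the same estimates say about the hypersymplectic flow of \cite{FY1}. Let $\omega$ be a triple of closed 2-forms spanning a definite 3-plane at each point. Changing its sign if necessary, we may assume that (\ref{quat}) holds. Define $g$ and $Q$ by (\ref{defQ}), with $\omega$ in place of $F_A$. The flow is $\del_t\omega=\diff\left(Q\,\diff^*(Q^{-1}\omega)\right)$.

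\begin{theorem}
Along any hypersymplectic flow on a compact four-manifold, $\max_X(Qv,v)$ is non-increasing for each $v\in\R^3$. In particular $Q$ and $Q^{-1}$ remain bounded. If initially $\lambda_1<4^{2/3}$ everywhere, the flow exists for all time.
\end{theorem}

\begin{proof}
Regard $\omega$ as taking values in the trivial bundle with its product connection. The curvature terms disappear from the proofs of Propositions \ref{Qevol} and \ref{gevol}, so (\ref{boxQ}) and (\ref{dtg}) hold with $\sigma=0$.

Let $u=(Qv,v)$ with $v\neq0$. At a given point choose a frame with $e_1$ parallel to $Q^{1/2}v$. Then $\nabla u=uP_{11}$ and
\[
\Box u=u\Big(|T_1|^2-\tfrac13|T|^2-\sum_a|P_{1a}|^2\Big).
\]
By (\ref{key}), $\Box u\leq0$ wherever $\nabla u=0$. This proves the first claim, and shows that $\max_X\lambda_1$ is non-increasing.

The proofs of Proposition \ref{pinchweight}, Proposition \ref{sub} and Theorem \ref{gradQ} use only this monotonicity and $\sigma\geq0$. So if initially $\lambda_1<4^{2/3}$, then $\nabla Q$, and with it $T$, stays bounded. By \cite[Theorem 1.3]{FY1}, a hypersymplectic flow extends past any finite time up to which $|T|$ is bounded.
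\end{proof}

{\small
\begin{thebibliography}{99}

\bibitem{BKN} S.~Bando, A.~Kasue and H.~Nakajima. On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth. \emph{Invent. Math.} 97, 1989.

\bibitem{CN} J.~Cheeger and A.~Naber. Regularity of Einstein manifolds and the codimension 4 conjecture. \emph{Ann. of Math.} 182, 2015.

\bibitem{C} G.~Chen. Shi-type estimates and finite time singularities of flows of $G_2$ structures. \emph{Q. J. Math.} 69, 2018. arXiv:1703.08526.

\bibitem{DeT} D.~DeTurck. Deforming metrics in the direction of their Ricci tensors. \emph{J. Differential Geom.} 18, 1983.

\bibitem{D} S.~K.~Donaldson. Two-forms on four-manifolds and elliptic equations. In \emph{Inspired by S.~S.~Chern}, World Scientific, 2006.

\bibitem{F} J.~Fine. A gauge theoretic approach to the anti-self-dual Einstein equations. arXiv:1111.5005.

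\bibitem{FKP} J.~Fine, K.~Krasnov and D.~Panov. A gauge theoretic approach to Einstein 4-manifolds. \emph{New York J. Math.} 20, 2014.

\bibitem{FP1} J.~Fine and D.~Panov. Symplectic Calabi--Yau manifolds, minimal surfaces and the hyperbolic geometry of the conifold. \emph{J. Differential Geom.} 82, 2009.

\bibitem{FP2} J.~Fine and D.~Panov. Circle-invariant fat bundles and symplectic Fano 6-manifolds. arXiv:1407.0840.

\bibitem{FY1} J.~Fine and C.~Yao. Hypersymplectic 4-manifolds, the $G_2$-Laplacian flow and extension assuming bounded scalar curvature. \emph{Duke Math. J.} 167, 2018. arXiv:1704.07620.

\bibitem{FY2} J.~Fine and C.~Yao. A report on the hypersymplectic flow. arXiv:2001.11755.

\bibitem{GT} M.~Gromov and W.~Thurston. Pinching constants for hyperbolic manifolds. \emph{Invent. Math.} 89, 1987.

\bibitem{HKW} S.~Hildebrandt, H.~Kaul and K.-O.~Widman. An existence theorem for harmonic mappings of Riemannian manifolds. \emph{Acta Math.} 138, 1977.

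\bibitem{H} N.~Hitchin. K\"ahlerian twistor spaces. \emph{Proc. London Math. Soc.} 43, 1981.

\bibitem{Kra} K.~Krasnov. Gravity as a diffeomorphism invariant gauge theory. \emph{Phys. Rev. D} 84, 2011.

\bibitem{Kro} P.~Kronheimer. A Torelli-type theorem for gravitational instantons. \emph{J. Differential Geom.} 29, 1989.

\bibitem{O} OpenAI. Deforming hypersymplectic four-manifolds to hyperk\"ahler triples. Preprint, github.com/openai/math, September 2026.

\end{thebibliography}
}

\end{document}
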